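\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Sb}{\mathrm{Sb}}
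\newcommand{\Ff}{\mathrm{Ff}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Sect}{\operatorname{Sect}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uy}{\underline{y}}
\newcommand{\CdR}{C_{\blacktriangle}}
\newcommand{\Hch}{H^{\mathrm{ch}}}

\title[Chiral homology of boundary vertex algebras]{Chiral homology of boundary vertex algebras, state spaces and Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the chiral homology, in all degrees and on curves of all genera, of the vertex superalgebras at the boundary of A-twisted 3d $\mathcal N=4$ gauge theories with sufficient matter. It is dual to the compactly supported cohomology of the moduli stack of gauge bundles with a holomorphic section, which is the state space of the bulk theory. This proves a conjecture of Gaiotto for a class of theories that includes SQED, every unitary quiver with large enough framing, and examples for every reductive gauge group. In genus zero the chiral homology is graded dual to the coordinate ring of the Coulomb branch.
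\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A 3d $\mathcal N=4$ gauge theory of cotangent type is given by a connected reductive group $G$ and a representation $N$. Its Higgs branch $M_H$ is the Hamiltonian reduction of $T^*N$, its Coulomb branch $M_C$ was constructed in \cite{BFN}, and the two are expected to be symplectic dual. The A-twist of the theory has a boundary condition that carries a vertex operator superalgebra $V$ \cite{CG}. This is the relative BRST reduction of symplectic bosons valued in $T^*N$ and free fermions valued in a second representation $W$, which is chosen to cancel the anomaly. For SQED with $n\geq3$ hypermultiplets, $V\cong L_1(\psl_{n|n})$ \cite{FS}.

One expects to recover the bulk theory from $V$, and two parts of this expectation have been studied closely. The associated variety of $V$ should be $M_H$ \cite{BF}. This was proved for SQED in \cite{FS}, for unimodular abelian theories in \cite{AFM}, and for several non-abelian families in \cite{ADS}. The self-extensions of the vacuum in a suitable category of modules should give $\C[M_C]$ \cite{CCG}. For abelian theories this was proved in \cite{BCDN}.

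These algebras were first introduced for a global purpose. Gaiotto \cite{Gai} conjectured that the state space of the twisted theory on a curve $C$ is a space of conformal blocks, and pointed out that these should be taken in the derived sense. The derived version of the coinvariants is the chiral homology $\Hch_\bullet(C,V)$ of Beilinson and Drinfeld \cite{BD}. The state space has an independent geometric description, due to Nakajima \cite{Nak} (see also \cite{BFK}). Fix a theta characteristic $K^{1/2}$ and let
\[
\fS=\{(P,v)\mid P\in\Bun_G(C),\ v\in H^0(C,N_P\otimes K^{1/2})\}.
\]
This stack has virtual dimension $d=(g-1)\dim G+\deg N_P$, a locally constant function, and the state space is its compactly supported cohomology. The two proposals combine as follows.

\begin{conjecture}[\cite{Gai,Nak}]\label{conj}
For every curve $C$ and every $k$,
\[
\Hch_k(C,V)^*\cong H_c^{k+d}(\fS,\cN).
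\]
\end{conjecture}

Cohomology is equivariant along the stabilisers, as explained in Section~\ref{sec:stacks}. The coefficient system $\cN$ is a rank one flat connection on $\Bun_G$. It comes from the determinants of the boundary fields (Proposition~\ref{prop:free}) and has no effect in genus zero.

Chiral homology is known in all degrees for commutative algebras, chiral envelopes and lattice algebras \cite{BD}, and for integrable affine algebras \cite{Roz}. For quasi-lisse algebras there are results on elliptic curves in low degree \cite{vEH,AvEL,SYZ}. We know of no earlier proof of Conjecture~\ref{conj} for an interacting theory.

For a cocharacter $\mu$ of a maximal torus of $G$, put
\[
2\Delta(\mu)=\sum_{w\in N}|w(\mu)|-2\sum_{\alpha>0}|\alpha(\mu)|,
\]
where $w$ runs over the weights of $N$ with multiplicity and $\alpha$ over the positive roots. We assume that there is a decomposition $N=N_0\oplus N_1$ such that
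\begin{enumerate}
\item[(H1)] $N_0$ contains a closed orbit with trivial stabiliser;
\item[(H2)] $2\Delta(\mu)\geq\sum_{w\in N_0}\max(-w(\mu),0)$ for all $\mu$.
\end{enumerate}
Replacing a summand of $N$ by its dual does not change $V$, and it is enough that (H1) and (H2) hold after such a replacement.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}, and let $W$ be any representation that cancels the anomaly. Then Conjecture~\ref{conj} holds. In particular $\Hch_k(C,V)$ is finite-dimensional for all $C$ and $k$.
\end{theorem}

The hypotheses hold in the following cases (Section~\ref{sec:examples}).
\begin{enumerate}
\item $G$ is a torus, and the weights of $N$ generate the character lattice and satisfy a linear relation in which each of them occurs. This includes SQED for $n\geq2$.
\item The theory is given by an arbitrary quiver, with dimensions $v_i$ and framings $w_i\geq\max(2v_i,3v_i-2)$.
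\item $G=SL_r$ with $n\geq\max(2r,\frac52r-2)$ flavours. This includes the chiral algebras of 4d conformal SQCD for $r\leq4$.
\item $G$ is arbitrary, $N=\g\oplus W$, and $W$ contains a closed orbit with trivial stabiliser.
\end{enumerate}

In genus zero the theorem finds the Coulomb branch in $V$, for non-abelian theories as well, and without a choice of module category.

\begin{corollary}\label{cor:coulomb}
Under the same hypotheses there is an isomorphism of graded vector spaces
\[
\bigoplus_k\Hch_k(\mathbb P^1,V)^*\cong\C[M_C].
\]
\end{corollary}

The proof of the theorem has three steps. First, free field correlation functions give a map from the chiral homology of $V$ to the de Rham cohomology of any quasi-compact open part of $\fS$. The difficulty is that $\fS$ is not quasi-compact, and all of its strata contribute. Second, we insert at one point a module on which an invariant function $f$ is invertible. This forces the section $v$ to be generically a point with trivial stabiliser. The gauge field is then determined by finitely many modifications at the zeros of $f(v)$, and we prove that the map is an isomorphism. Third, we show that the vacuum is a quotient of such a module. Using this presentation at $m$ different points shifts the cone of the map by $m$ degrees. Hypothesis (H2) gives a bound on the cone that does not depend on $m$, and so the cone vanishes.

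Our presentation of the vacuum generalises the familiar one of the rank one $\beta\gamma$ vacuum by a relaxed module \cite{RW}. Localisation at gauge invariant functions is also central in \cite{ADS,AFM}, and we claim no novelty for the vanishing of BRST cohomology outside degree zero that we obtain on the way. The general formalism is that of \cite{BD,GLC}, and we list below the parts of it that we use.

\section{Preliminaries}

\subsection{Notation \& conventions}
We work over $\C$ and assume $G\neq1$. Functors are derived, complexes are graded cohomologically, and spaces of sections are derived schemes or stacks. Fermion parity is a separate $\mathbb Z/2$-grading, which we suppress. Untwisted $D$-modules are right modules.

For a representation $E$ put $\kappa_E(\xi,\xi')=\operatorname{tr}_E(\xi\xi')$. Anomaly cancellation means
\[
\kappa_N=\kappa_W+\kappa_\g .
\]
The curve $C$ is smooth, connected and projective of genus $g$. When a bundle $P$ is understood we write $h^i(E)=\dim H^i(C,E_P\otimes K^{1/2})$. We fix distinct points $\ux=\{x_1,\dots,x_m\}$ with $m\geq1$, a formal coordinate $t$ and a square root of $dt$ at each of them, and put
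\[
\ell=K^{1/2}(x_1+\dots+x_m).
\]
The letter $U$ always denotes a quasi-compact open substack of $\Bun_G$.

\subsection{The boundary vertex algebra}
Let $\Sb$ be the $\beta\gamma$-system on $N$ and $\Ff$ the $bc$-system on $W$, with all generators of weight $\frac12$. They contain $\g$-currents of levels $-\kappa_N$ and $\kappa_W$.

\begin{definition}
The \textbf{boundary vertex algebra} is $V=H^{\frac\infty2+\bullet}(\widehat\g,\g;\Sb\otimes\Ff)$.
\end{definition}

Write a loop in $N$ as $\gamma(t)=\sum\gamma_nt^n$. The modes of $\Sb$ are the coordinates $\gamma_n$ and the corresponding derivatives $\partial_n$. A $G$-equivariant holonomic $D$-module $\cM$ on $N$ gives an $\Sb$-module
\begin{equation}\label{eq:module}
\Sb(\cM)=\C[\gamma_n: n\geq0]\otimes\cM\otimes\C[\partial_n:n\leq-2],
\end{equation}
where $\gamma_{-1}$ and $\partial_{-1}$ act on $\cM$. This functor is exact, and it sends the delta module $\delta$ at the origin to the vacuum.

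Give $\cM$ degree $0$, $\gamma_n$ degree $n+1$ and $\partial_n$ degree $-n-1$. Then $\Sb(\cM)$ is non-negatively graded and a current mode $J_n$ has degree $-n$. Hence $\Sb(\cM)$ is a representation of $L^+G=G[\![t]\!]$. When $\cM_i$ is placed at $x_i$, we write $\cM=\cM_1\boxtimes\dots\boxtimes\cM_m$ and keep the notation $\Sb(\cM)$.

\subsection{Chiral homology}
By a \emph{family} we mean a $D$-module $\cF$ on the Ran space of finite subsets $\uy\subset C$ that contain $\ux$. Its $!$-fibres are written $\cF_{\uy}$, and its homology is
\[
\textstyle\int\cF=\operatorname{colim}_IC_{\mathrm{dR}}(C^I,\cF).
\]
A family is \emph{unital} if it comes with coherent maps $\cF_{\uy}\to\cF_{\uy'}$ for $\uy\subset\uy'$. For $Z\to C$ affine, $L^+Z$ is the family of spaces of sections over the formal neighbourhood of $\uy$, and $\Sect Z$ is the space of global sections.

We use the following facts, which also hold over a base. See \cite[\S\S4.2--4.4, 4.6, 4.8]{BD} and \cite[\S11 and Appendices B, C, F]{GLC}.
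\begin{enumerate}
\item[(R1)] The functor $\int$ commutes with colimits. A map of families is an isomorphism if it is so on all geometric fibres.
\item[(R2)] On unital families, $\int$ is symmetric monoidal and does not change when $\ux$ is enlarged. It sends a constant family to its fibre.
\item[(R3)] $\int\cO(L^+Z)=\cO(\Sect Z)$.
\item[(R4)] A vertex algebra with a module at each $x_i$ defines a unital family, and chiral homology is $H^{-k}$ of its homology. If the algebra and the modules lie in degree zero, this complex lies in degrees $\leq0$, and $H^0$ is the space of coinvariants.
\item[(R5)] For $\Sb$ twisted by $P$, chiral homology is the homology of the abelian Lie algebra
\[
R_{\mathrm{out}}=H^0(C\setminus\ux,(N\oplus N^*)_P\otimes K^{1/2})
\]
with coefficients in the modules at $\ux$. For $\Ff$ it is a line in degree zero.
\end{enumerate}
If $\cF$ is a unital family of $\cO(L^+Z)$-modules, then (R1)--(R3) applied to the bar construction give
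\begin{equation}\label{eq:basechange}
\int\cF\ \xrightarrow{\ \sim\ }\ \int\cF\otimes_{\cO(L^+Z)}\cO(\Sect Z).
\end{equation}

\subsection{Cohomology of stacks}\label{sec:stacks}
For a quasi-compact stack $X$ with affine stabilisers, let $\CdR(X,-)$ be the renormalised de Rham cohomology of \cite[\S9]{DG}. It commutes with colimits and is ordinary de Rham cohomology on schemes. For a connected group $H$ with reductive quotient $H_{\mathrm{red}}$,
\begin{equation}\label{eq:BH}
\CdR(BH,\omega)=H_\bullet(BH)[\dim H_{\mathrm{red}}-2\dim H].
\end{equation}
We define $H_c^k(X,\cN)$ as the dual of $H^{-k}\CdR(X,\omega\otimes\cN^{-1})$. For $X=Y/GL_r$ this is the equivariant compactly supported cohomology of $Y$ in degree $k+r^2$, so it is finite-dimensional. For $\fS$ we take the direct limit over the open substacks $\fS_U$ lying over $U$.

\begin{lemma}\label{lem:amplitude}
Let $\cF$ be a bounded holonomic complex on $X$. Suppose that its $!$-fibre at each point $s$ lies in degrees $\leq a-2\dim\Aut(s)$. Then $\CdR(X,\cF)$ lies in degrees $\leq a$.
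\end{lemma}
\begin{proof}
The triangles $i_*i^!\to\mathrm{id}\to j_*j^!$ allow us to pass to the strata of a stratification. We may thus assume that $X$ is a gerbe over a smooth variety and that $\cF$ is a shifted connection. By \eqref{eq:BH}, the direct image to the variety has $!$-fibres in degrees $\leq a$. A connection whose $!$-fibres lie in degree $b$ has de Rham cohomology in degrees $\leq b$.
\end{proof}

\subsection{Localisation on $\Bun_G$}
Let $\Rep(L^+G)$ be the ind-completion of the bounded derived category of finite-dimensional representations. Its bounded below objects are ordinary complexes of representations, and group cohomology $\Gamma(L^+G,-)$ commutes with colimits on it. Let $KL_\kappa$ be the corresponding category of $L^+G$-integrable $\widehat\g$-modules of level $\kappa$. We use the same notation for families of such objects.

Let $\widehat U\to U$ be the $L^+G$-torsor of trivialisations near $\uy$, and let $\ev^*$ be the functor of associated bundles. Suppose that $\kappa+\kappa'=-\kappa_\g$. The next facts are in \cite[\S\S2, 10--13]{GLC}.
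\begin{enumerate}
\item[(L1)] The relative BRST complex of $M\otimes M'$ defines a factorisation pairing $\langle M,M'\rangle$ between $KL_\kappa$ and $KL_{\kappa'}$. If $M$ is induced from $E\in\Rep(L^+G)$, then $\langle M,M'\rangle=\Gamma(L^+G,E\otimes M')$.
\item[(L2)] The functor $\Gamma(\widehat U,-)$ from $\kappa$-twisted left $D$-modules on $U$ to $KL_\kappa$ has a left adjoint $\Loc$. It is obtained from a strongly $L^+G$-equivariant functor from $\widehat\g$-modules to twisted $D$-modules on $\widehat U$. If $\cF$ is $\kappa'$-twisted, then $\Loc M\otimes\cF$ is a right $D$-module and
\[
\langle M,\Gamma(\widehat U,\cF)\rangle\cong\CdR(U,\Loc M\otimes\cF).
\]
\item[(L3)] If $M$ is the family of a vertex algebra containing the currents, with modules at $\ux$, then the $\cO$-module underlying $\int\Loc M$ is the twisted chiral homology $\int\ev^*M$.
\end{enumerate}

\section{Free fields \& the moduli of sections}

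By (R5) and (L3), $\Theta=\int\Loc\Ff$ is a line bundle with a twisted connection. The map $\Loc\Ff\to\Theta$ is adjoint to a map $\Ff\to\Gamma(\widehat U,\Theta)$, which sends a state to its correlation function. Put
\[
\cA(\cM)=\Bigl(\int\Loc\Sb(\cM)\Bigr)\otimes\Theta .
\]
This is the $D$-module of derived coinvariants of the free fields. When all $\cM_i=\delta$ it is independent of $\ux$, and we call it $\cA$. By (L2) we obtain the \textbf{comparison map}
\[
\Phi_U(\cM):\ \int\langle\Sb(\cM),\Ff\rangle\longrightarrow\int\langle\Sb(\cM),\Gamma(\widehat U,\Theta)\rangle\cong\CdR(U,\cA(\cM)).
\]
It is natural in each $\cM_i$ and compatible with shrinking $U$. When all $\cM_i=\delta$, its source computes the chiral homology of $V$.

We first describe the target. Let $\pi:\fS(\ux)\to\Bun_G$ be the stack of bundles with a section of $N_P\otimes\ell$, and let $\res$ take a section to its $m$ polar coefficients. We normalise the twist of $\cM$ by $P$ so that its $!$-restriction to each fibre $N^m$ is $\cM$.

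\begin{proposition}\label{prop:free}
There is a rank one flat connection $\cN$ on $\Bun_G$ such that
\[
\cA(\cM)\cong\cN^{-1}\otimes\pi_*\res^!\cM\,[-d].
\]
In particular $\cA(\cM)$ is bounded and holonomic on each $U$, and
\[
\CdR(U,\cA)\cong\CdR(\fS_U,\omega\otimes\cN^{-1})[-d].
\]
\end{proposition}
\begin{proof}
Choose $n\geq1$ such that, for all $P\in U$,
\[
H^0(N_P\otimes K^{1/2}(-n\ux))=0=H^1(N_P\otimes K^{1/2}(n\ux)).
\]
Let $\mathbb W=\bigoplus_it^{-n}N[\![t]\!]/t^nN[\![t]\!]$, and let $\mathbb W_U$ be the associated vector bundle on $U$. The spaces $\mathbb H=H^0(N_P\otimes K^{1/2}(n\ux))$ form a subbundle of $\mathbb W_U$. By Serre duality its annihilator is $\mathbb H^\perp=H^0(N_P^*\otimes K^{1/2}(n\ux))$.

As in \eqref{eq:module}, any $D$-module $\cM'$ on $\mathbb W$ gives a module $\Sb_n(\cM')$. It is freely generated from $\cM'$ by the $\gamma_j$ with $j\geq n$ and the $\partial_j$ with $j<-n$. The module $\Sb_n(D_{\mathbb W})$ has a second, commuting action of $D_{\mathbb W}$, and it is strongly equivariant for the diagonal action of $L^+G$. By (L2), applying $\int\Loc(-)\otimes\Theta$ to it gives a $D$-module $\mathcal G$ on the total space of $\mathbb W_U$. Since $\Sb_n(\cM')=\Sb_n(D_{\mathbb W})\otimes_{D_{\mathbb W}}\cM'$, this $D$-module is the integral kernel of the functor $\cM'\mapsto\int\Loc\Sb_n(\cM')\otimes\Theta$.

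Forget the connection along $U$. By (L3) and (R5), $\mathcal G$ is then the homology of $R_{\mathrm{out}}$ with coefficients in $\Sb_n(D_{\mathbb W})$, tensored with $\Theta$. By the choice of $n$, a complement to $\mathbb H\oplus\mathbb H^\perp$ in $R_{\mathrm{out}}$ projects isomorphically onto the span of the free generators above. It therefore acts freely, with coinvariants $D_{\mathbb W}$. What remains is the Koszul complex of $\mathbb H\oplus\mathbb H^\perp$ acting on $D_{\mathbb W}$. This resolves the delta module of the subspace $\mathbb H$.

By Kashiwara's equivalence, $\mathcal G$ is thus the direct image of a flat line bundle on $\mathbb H$ that is trivial along the fibres of $\mathbb H\to U$. Such a line bundle is pulled back from $U$, and we call it $\cN^{-1}$. The kernel for $n$ is obtained from the kernel for $n+1$ by restriction and integration, so these line bundles glue as $U$ grows.

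Now $\Sb(\cM)=\Sb_n(\cM')$, where $\cM'$ is pulled back from $N^m$ to the subspace of $\mathbb W$ of series with simple poles and then extended by zero. This subspace meets $\mathbb H$ in $H^0(N_P\otimes\ell)$. Base change gives the formula, up to a shift on each component of $\Bun_G$.

To find the shift take $\cM=\delta$. The subspace of $R_{\mathrm{out}}$ consisting of global sections acts on the vacuum module by independent derivatives, and a complement acts freely. So the chiral homology at $P$ is a line in degree $-h^0(N)-h^1(N)$. The $!$-fibre of $\cA$ is this line shifted by $[-\dim\Bun_G]$, whereas the $!$-fibre of $\pi_*\res^!\delta$ is a line in degree $-2h^0(N)$. The difference is $d=\dim\Bun_G+h^0(N)-h^1(N)$.
\end{proof}

The next bound is the only place where (H2) is used.

\begin{proposition}\label{prop:bound}
Assume \textup{(H2)}. There is a constant $c$, independent of $m$ and $U$, with the following property. If each $\cM_i$ is the exterior product of a holonomic $D$-module on $N_0$, placed in degree zero, and the delta module on $N_1$, then $\CdR(U,\cA(\cM))$ lies in degrees $\leq c$.
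\end{proposition}
\begin{proof}
The $!$-fibre of $\pi_*\res^!\cM$ at $P$ is a tensor product of contributions from $N_0$ and $N_1$. The contribution of $N_1$ is a line in degree $-2h^0(N_1)$.

For $N_0$, the linear map $\res:H^0((N_0)_P\otimes\ell)\to N_0^m$ has a kernel of dimension $h^0(N_0)$ and a cokernel of dimension at most $h^1(N_0)$. The $!$-restriction of a $D$-module to the image therefore lies in degrees $\leq h^1(N_0)$. De Rham cohomology of an affine space is right exact, and the kernel contributes the shift $[2h^0(N_0)]$. So this contribution lies in degrees $\leq h^1(N_0)-2h^0(N_0)$.

After the shift by $d$, the fibre of $\cA(\cM)$ lies in degrees at most
\[
\dim\Bun_G-h^0(N_0)-h^0(N_1)-h^1(N_1).
\]

Let $\mu$ be the Harder--Narasimhan type of $P$, a rational cocharacter. The slopes of an associated bundle $E_P$ are the numbers $w(\mu)$ for $w\in E$ \cite{RR}. By Riemann--Roch,
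\begin{gather*}
h^0(E)=\sum_{w\in E}\max(w(\mu),0)+O(1),\qquad h^1(E)=\sum_{w\in E}\max(-w(\mu),0)+O(1),\\
\dim\Aut(P)=\sum_{\alpha>0}|\alpha(\mu)|+O(1),
\end{gather*}
with errors bounded independently of $P$. Hence
\[
h^0(N_0)+h^0(N_1)+h^1(N_1)-2\dim\Aut(P)=2\Delta(\mu)-\sum_{w\in N_0}\max(-w(\mu),0)+O(1).
\]
This is bounded below by (H2), and Lemma~\ref{lem:amplitude} applies.
\end{proof}

\section{A presentation of the vacuum module}

From now on we assume (H1), and fix $v_0\in N_0$ with closed orbit and trivial stabiliser.

\subsection{The free locus}
Choose a faithful representation $G\subset SL(E)$ and let $r=\dim E$. Restriction to $Gv_0\cong G$ is surjective on functions, so evaluation at $v_0$ maps $(\C[N_0]\otimes E)^G$ onto $E$. We can therefore choose homogeneous equivariant polynomial maps $e_1,\dots,e_r:N_0\to E$ whose values at $v_0$ form a basis. Put
\[
e=(e_1,\dots,e_r),\qquad f=\det e,\qquad Q=N_0/\!/G .
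\]
Then $f$ is a homogeneous invariant with $f(v_0)\neq0$. Its degree is at least two, because $E^G$ has codimension at least two in $E$. Where $f\neq0$, the map $e$ is an equivariant map to $GL_r$. Consequently $(N_0)_f\to Q_f$ is a $G$-torsor.

\begin{lemma}\label{lem:sequence}
There is an exact sequence of $G$-equivariant holonomic $D$-modules on $N_0$
\[
0\to\cI\to\cJ\to\delta\to0
\]
such that $f$ acts invertibly on $\cJ$ and the generator of $\delta$ lifts to a $G$-invariant vector $\eta\in\cJ$.
\end{lemma}
\begin{proof}
Let $Y=\C^\times Gv_0$. It is closed in $(N_0)_f$, and it is the quotient of $\C^\times\times G$ by a finite subgroup. Let $\cJ$ be the direct image to $N_0$ of the $D$-module of top forms on $Y$, and let $\eta$ be an invariant volume form. Let $Y_c$ be the orbit of $v_0$ under a maximal compact subgroup of $\C^\times\times G$. We normalise $\eta$ by $\int_{Y_c}\eta=1$.

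Regard $\delta$ as the space of functionals on $\C[N_0]$ that vanish in high degrees. For a top form $\alpha$ on $Y$ and a differential operator $D$ on $N_0$, send $\alpha\cdot D$ to the functional
\[
h\longmapsto\int_{Y_c}(Dh)|_Y\,\alpha .
\]
This is well defined by Stokes' theorem, and it is $D$-linear. The functional vanishes in high degrees because $Y_c$ is stable under the unit circle. For the same reason $\eta$ is sent to evaluation at $0$, which generates $\delta$.
\end{proof}

We take the exterior product with the delta module on $N_1$, and write $\cI$ and $\cJ$ also for the resulting $D$-modules on $N$.

\subsection{The order filtration}
Let $\Sb(\cM)_{\leq p}$ consist of the vectors killed by any product of $p+1$ modes of $\gamma$ that vanish on $L^+(N\otimes\ell)$. This definition makes sense over the Ran space. At a point of $\ux$ it gives the filtration by degree in the $\partial_n$ with $n\leq-2$, and at other points by degree in the $\partial_n$ with $n\leq-1$.

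The filtration is preserved by $L^+G$ and by the functions on $L^+(N\otimes\ell)$. The loop algebra $L\g$ acts by vector fields, so it raises the filtration by at most one. We have
\[
\gr\Sb(\cM)=\Sb(\cM)_{\leq0}\otimes\operatorname{Sym}\bigl(L(N\otimes\ell)/L^+(N\otimes\ell)\bigr).
\]
Let $\mathsf K(\cM)=\gr\Sb(\cM)\otimes\Lambda^\bullet(L\g/L^+\g)$ be the Koszul complex of the map $\xi\mapsto\xi\cdot\gamma$. It is a unital family of $\cO(L^+(N\otimes\ell))$-modules in $\Rep(L^+G)$.

\begin{lemma}\label{lem:filtration}
For bounded below $M'\in KL_{\kappa_W}$, the family $\langle\Sb(\cM),M'\rangle$ has an exhaustive filtration indexed by $p\geq0$. It is natural in $M'$, and its associated graded is $\Gamma(L^+G,\mathsf K(\cM)\otimes M')$.
\end{lemma}
\begin{proof}
Use the standard resolution of $\Sb(\cM)$ by the modules induced from $\Sb(\cM)\otimes\Lambda^j(L\g/L^+\g)$. The modules induced from $\Sb(\cM)_{\leq p-j}\otimes\Lambda^j(L\g/L^+\g)$ form a finite subcomplex. The only term of the differential that does not lower $p$ is the action of $L\g$ on $\Sb(\cM)$. So the associated graded is induced from $\mathsf K(\cM)$, and (L1) applies. On the BRST complex, this is the filtration in which the $b$-ghosts have degree one.
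\end{proof}

\begin{proposition}\label{prop:vanish}
At a single point, the BRST cohomologies of $\Sb(\cI)\otimes\Ff$, of $\Sb(\cJ)\otimes\Ff$ and of $\Sb\otimes\Ff$ all lie in degree zero.
\end{proposition}
\begin{proof}
The function $f(\gamma_{-1})$ acts invertibly on $\mathsf K(\cJ)$. So $\mathsf K(\cJ)$ is a complex of sheaves on the affine open subset of $t^{-1}N[\![t]\!]$ where $\gamma_{-1}$ lies in $(N_0)_f\times N_1$. This open subset is an $L^+G$-torsor over an affine scheme, so $\Gamma(L^+G,-)$ is exact on such sheaves.

On the same open subset, the map
\[
L\g/L^+\g\to N(\!(t)\!)/t^{-1}N[\![t]\!],\qquad\xi\mapsto\xi\cdot\gamma,
\]
is block triangular, and its diagonal blocks $\xi\mapsto\xi\cdot\gamma_{-1}$ are split injections. Hence the Koszul complex has cohomology only in degree zero. By Lemma~\ref{lem:filtration}, the claim holds for $\cJ$.

The vector $\eta\otimes|0\rangle$ is $G$-invariant and has lowest degree. It is therefore killed by all $J_n$ with $n\geq0$, and it defines a BRST cocycle that maps to the vacuum of $V$. The map from the BRST cohomology of $\Sb(\cJ)\otimes\Ff$ to $V$ is a map of $V$-modules, so it is surjective. Thus $V$ lies in degree zero. The long exact sequence then gives the claim for $\cI$.
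\end{proof}

\section{Comparison on the free locus}

Suppose that a bundle $P$ has a section $v$ of $(N_0)_P\otimes\ell$ with $f(v)\neq0$. Then $e(v)$ embeds the fixed bundle $\bigoplus_j\ell^{-\deg e_j}$ into $E_P$, which has the same rank and degree zero. So the bundles $E_P$ that occur form a bounded family. Since $\Bun_G\to\Bun_{SL_r}$ is of finite type, so do the bundles $P$. We call $U$ \textbf{large} for $\ux$ if it contains all of them.

\begin{theorem}\label{thm:freelocus}
If $\cM_i=\cJ$ for some $i$ and $U$ is large for $\ux$, then $\Phi_U(\cM)$ is an isomorphism.
\end{theorem}
\begin{proof}
\emph{Step 1: the associated graded.} By Lemma~\ref{lem:filtration} and (R1), it suffices to treat the associated graded map. Put $\cE=\mathsf K(\cM)\otimes\Ff$. The graded source is $\int\Gamma(L^+G,\cE)$. By the projection formula, the graded target is $\int\Gamma(U,\ev^*\mathsf K(\cM)\otimes\Theta)$. Since $\Theta=\int\ev^*\Ff$, (R2) identifies this with $\int\Gamma(U,\ev^*\cE)$. We must therefore show that pullback gives an isomorphism
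\begin{equation}\label{eq:graded}
\int\Gamma(L^+G,\cE)\longrightarrow\int\Gamma(U,\ev^*\cE).
\end{equation}

\emph{Step 2: passing to global sections.} Let $Q_\ell\to C$ be the twist of the cone $Q$ by $\ell$, and let $S=\Sect Q_\ell$. Let $\fS_0$ be the stack of bundles in $U$ with a section of $(N_0)_P\otimes\ell$.

Apply \eqref{eq:basechange} to the source of \eqref{eq:graded} with $Z=Q_\ell$. Apply it to the target, over the base $U$, with $Z=(N_0)_P\otimes\ell$. The map \eqref{eq:graded} becomes the homology of the map of unital families
\begin{equation}\label{eq:global}
\Gamma\bigl(L^+G,\ \cE\otimes_{\cO(L^+Q_\ell)}\cO(S)\bigr)\longrightarrow\Gamma(\fS_0,\cE).
\end{equation}
This map is pullback along
\begin{equation}\label{eq:stackmap}
\fS_0\longrightarrow\bigl[L^+(N_0\otimes\ell)/L^+G\bigr]\times_{L^+Q_\ell}S .
\end{equation}

\emph{Step 3: fixing the value of $f$.} The line bundle $\ell^{\deg f}$ has degree greater than $2g-2$. So $\mathbb A=\Sect\ell^{\deg f}$ is an ordinary vector space, and $f$ gives a map $S\to\mathbb A$. The map \eqref{eq:global} is linear over the polynomial ring $\cO(\mathbb A)$. A complex over this ring vanishes if all its geometric fibres do. We may therefore base change to a point $\varphi\in\mathbb A(\Bbbk)$, with $\Bbbk$ an algebraically closed field.

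The function $\varphi\mapsto\varphi(x_i)$ acts as $f(\gamma_{-1})$, which is invertible on $\cE$. So both sides vanish if $\varphi=0$. Let $\varphi\neq0$. By (R2) we may restrict to those $\uy$ that contain the zeros of $\varphi$. By (R1) it is then enough to show that \eqref{eq:global} is an isomorphism for each such $\uy$, after the base change.

\emph{Step 4: gluing.} After the base change, write the target of \eqref{eq:stackmap} as $\cY=[\operatorname{Spec}\cR/L^+G]$, where
\[
\cR=\cO(L^+(N_0\otimes\ell))\otimes_{\cO(L^+Q_\ell)}\cO(S)\otimes_{\cO(\mathbb A)}\Bbbk .
\]
We claim that \eqref{eq:stackmap} is now an isomorphism.

A point of $\cY$, with values in a derived affine scheme, consists of a section $\sigma$ of $Q_\ell$ with $f(\sigma)=\varphi$, together with a lift of $\sigma$ to $[N_0\otimes\ell/G]$ over the formal neighbourhood of $\uy$. Away from $\uy$ the section $\sigma$ lands in $Q_f=[(N_0)_f/G]$, so there it has a unique lift. By formal gluing of bundles and their sections (\cite{BL}, and \cite[\S7.4]{Lur} over a derived base), the two lifts determine a unique lift over $C$. Its underlying bundle lies in $U$, because $U$ is large. This proves the claim.

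\emph{Step 5: group cohomology.} It remains to show that
\[
\Gamma(L^+G,\cF)\to\Gamma(\cY,\cF)
\]
is an isomorphism for every $\cR$-module $\cF$ in $\Rep(L^+G)$. This needs an argument because $\cR$ may be unbounded.

By Step 4, $\cY$ is quasi-compact and almost of finite type, with affine stabilisers. So $\Gamma(\cY,-)$ commutes with colimits and has finite cohomological amplitude \cite[\S1]{DG}. The two functors thus both commute with colimits, and they agree on bounded objects. The category of $\cR$-modules is generated by connective ones. Truncating, we see that it suffices to bound the cohomological amplitude of $\Gamma(L^+G,-)$ on connective $\cR$-modules.

Let $\cR_1$ be the Koszul algebra over $\cO(L^+(N_0\otimes\ell))\otimes\Bbbk$ of the following finite set of equations: at each $y\in\uy$, the series $f(\gamma)$ and $\varphi$ agree up to and including order $\operatorname{ord}_y\varphi$. Then $\cR$ is an $\cR_1$-algebra. Connective $\cR_1$-modules are generated under colimits by the modules $\cR_1\otimes E'$, with $E'$ a finite-dimensional representation. These are bounded, and their cohomologies are equivariant sheaves on $Y_1=\operatorname{Spec}H^0(\cR_1)$.

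On $Y_1$, the matrix $e(\gamma)$ at $y$ has regular entries and determinant of order exactly $\operatorname{ord}_y\varphi$. So $Y_1$ has an affine $L^+G$-equivariant map to the space of such matrices. The quotient of this space by $L^+GL_r$ is a projective subscheme of a product of affine Grassmannians. Its quotient by $L^+G$ is affine over that subscheme, because $GL_r/G$ is affine. Hence $Y_1/L^+G$ is affine over a projective scheme, and it has finite cohomological dimension. This gives the required bound.
\end{proof}

\section{Chiral homology of $V$}

\subsection{The main theorem}
We now prove a more precise form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:precise}
Assume \textup{(H1)} and \textup{(H2)}, and fix $k$. For all sufficiently large $U$, the comparison map induces an isomorphism
\[
\Hch_k(C,V)\xrightarrow{\ \sim\ }H^{-k}\CdR(U,\cA).
\]
Consequently $\Hch_k(C,V)^*\cong H_c^{k+d}(\fS,\cN)$, and this space is finite-dimensional.
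\end{theorem}
\begin{proof}
Let $c\geq0$ be a constant as in Proposition~\ref{prop:bound}. Choose $m>k+c+1$ points, and let $U$ be large for them. Write $\mathcal T(\cM)$ for the cone of $\Phi_U(\cM)$, and put
\[
\cM^{(j)}=\cI^{\boxtimes j}\boxtimes\delta^{\boxtimes(m-j)},\qquad0\leq j\leq m.
\]
Lemma~\ref{lem:sequence}, applied at $x_{j+1}$, gives an exact triangle
\[
\mathcal T(\cM^{(j+1)})\to\mathcal T\bigl(\cI^{\boxtimes j}\boxtimes\cJ\boxtimes\delta^{\boxtimes(m-j-1)}\bigr)\to\mathcal T(\cM^{(j)}).
\]
The middle term vanishes by Theorem~\ref{thm:freelocus}. Therefore
\[
\mathcal T(\cM^{(0)})\cong\mathcal T(\cM^{(m)})[m].
\]

The source of $\Phi_U(\cM^{(m)})$ lies in degrees $\leq0$, by Proposition~\ref{prop:vanish} and (R4). Its target lies in degrees $\leq c$, by Proposition~\ref{prop:bound}. So $\mathcal T(\cM^{(0)})$ lies in degrees $\leq c-m<-k-1$. This proves the first statement.

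In particular, the groups $H^{-k}\CdR(U,\cA)$ stabilise as $U$ grows. By Proposition~\ref{prop:free}, they are dual to the finite-dimensional spaces $H_c^{k+d}(\fS_U,\cN)$.
\end{proof}

Replacing a summand of $N$ by its dual changes neither $V$ nor $\cA$, and Proposition~\ref{prop:free} holds without hypotheses. This is why it suffices to check (H1) and (H2) after such a replacement.

\subsection{Examples}\label{sec:examples}
We check the four cases listed in the introduction. For a cocharacter $\mu$ of $GL_r$, let $|\mu|$ be the sum of the absolute values of its entries. Then $\sum_{\alpha>0}|\alpha(\mu)|\leq(r-1)|\mu|$.

\emph{Tori.} Take $W=N$. After changing the signs of some weights, the linear relation has positive coefficients. Then $(1,\dots,1)$ has a closed orbit and trivial stabiliser. With $N_0=N$, (H2) is immediate.

\emph{Quivers.} To cancel the anomaly, obtain $W$ from $N$ by replacing $2v_i$ framing summands at each node with two copies of the determinant character. Dualise $v_i$ framing summands at each node, and take
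\[
N_0=\bigoplus_i\bigl(\operatorname{Mat}_{v_i}\oplus\operatorname{Mat}_{v_i}^*\bigr).
\]
The point consisting of identity matrices satisfies (H1). The right side of (H2) is $\sum_iv_i|\mu_i|$, and the left side is at least $\sum_i(w_i-2v_i+2)|\mu_i|$. So (H2) holds if $w_i\geq3v_i-2$.

\emph{$SL_r$ with $n$ flavours.} Take $W=(\C^r)^{n-2r}$ and $N_0=\operatorname{Mat}_r$, with $v_0$ the identity matrix. The right side of (H2) is $\frac r2|\mu|$, and the left side is at least $(n-2r+2)|\mu|$.

\emph{Theories with an adjoint.} For $N=\g\oplus W$ the anomaly cancels, and $2\Delta(\mu)=\sum_{w\in W}|w(\mu)|$. So (H2) holds with $N_0=W$.

\begin{example}
Let $V=L_1(\psl_{n|n})$ with $n\geq3$, so that $G=\C^\times$ and $N=W=\C^n$. Let $C$ be an elliptic curve, with $K^{1/2}$ trivial. Line bundles of degree $j\neq0$ contribute only to $k\geq n|j|-1$, and the trivial bundle only to $k\geq2n-1$.

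On the remaining bundles, $\cA$ is the line spanned by the vacuum. Its connection is given by the one-point function of the total current. This vanishes, since the bosons and the fermions have the same propagator. Hence
\[
\Hch_0(C,V)^*\cong H^1_c(C\setminus\{0\})\cong\C^2 .
\]
This agrees with the supercharacter $\eta(\tau)^2$ computed in \cite{AFM}, whose modular transforms span the plane with basis $\eta^2$ and $\tau\eta^2$.
\end{example}

\begin{remark}
Our hypotheses imply that the theory is good, in the sense that $\Delta(\mu)>0$ for $\mu\neq0$. They do not hold for all good theories. For instance, we do not treat $T[SU(r)]$ for $r\geq3$, or $GL_r$ with $n$ flavours in the range $2r\leq n<3r-2$. Theorem~\ref{thm:freelocus} needs only (H1).
\end{remark}

\subsection{Symplectic dual pairs from $V$}

\begin{proof}[Proof of Corollary~\ref{cor:coulomb}]
On $\mathbb P^1$, bundles are classified by dominant cocharacters $\mu$. The corresponding stratum of $\fS$ is the quotient of a vector space of dimension $\sum_w\max(w(\mu),0)$ by $\Aut(P_\mu)$. This group is connected. Its reductive quotient is the centraliser $L_\mu$ of $\mu$, and its unipotent radical has dimension $\sum_{\alpha(\mu)>0}(\alpha(\mu)+1)$. Moreover $d=\sum_ww(\mu)-\dim G$.

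The connection $\cN$ is trivial on each stratum. By \eqref{eq:BH}, the stratum contributes a copy of $H^\bullet(BL_\mu)$ that starts in degree
\[
k=2\sum_w\max(w(\mu),0)-2\sum_{\alpha(\mu)>0}(\alpha(\mu)+1)-\dim L_\mu-d=2\Delta(\mu).
\]
The parity of $2\Delta(\mu)$ is constant on each component of $\Bun_G$, and $H^\bullet(BL_\mu)$ is even. So the spectral sequence of the stratification degenerates. Theorem~\ref{thm:precise} gives
\[
\sum_k\dim\Hch_k(\mathbb P^1,V)\,q^k=\sum_{\mu\text{ dominant}}q^{2\Delta(\mu)}\sum_j\dim H^j(BL_\mu)\,q^j .
\]
The right side is the monopole formula, which is the Hilbert series of $\C[M_C]$ \cite[\S2]{BFN}.
\end{proof}

For SQED with $n\geq3$ the sum is $(1-q^2)^{-1}\sum_{j\in\mathbb Z}q^{n|j|}$, the Hilbert series of the $A_{n-1}$ singularity. Thus the associated variety of $L_1(\psl_{n|n})$ is the minimal nilpotent orbit closure of $\mathfrak{sl}_n$ \cite{FS}, and its chiral homology on the sphere is graded dual to the functions on the symplectic dual variety. The same conclusion holds whenever our hypotheses apply and the associated variety is known to be $M_H$. We have not identified the multiplication of $\C[M_C]$ in these terms.

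\end{document}
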